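# Every reflexive Banach space is bi-Lipschitz equivalent to a stable metric space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kalton proved that every stable metric space embeds coarsely and uniformly into a reflexive Banach space, and asked whether the converse holds. We show that every reflexive Banach space, separable or not, carries a stable metric that is within a factor 3 of the norm distance. The constant 3 is optimal, even for renormings of $\ell_2$.

## 1. Introduction

All Banach spaces are real. A metric $d$ is *stable*, in the sense of Krivine and Maurey [KM], if
$$\lim_{n,\mathcal U}\lim_{m,\mathcal V}d(x_n,y_m)=\lim_{m,\mathcal V}\lim_{n,\mathcal U}d(x_n,y_m)$$
for all bounded sequences $(x_n),(y_m)$ and all ultrafilters $\mathcal U,\mathcal V$ on $\mathbb N$. We use the same word for other functions of two variables on a Banach space.

Kalton [K, Theorem 2.1] proved that every stable metric space embeds into a reflexive Banach space by a map that is both a coarse and a uniform embedding. He then asked:

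> **[K, Problem 6.1]** Does every (separable) reflexive Banach space embed coarsely, or uniformly, into a stable metric space?
>
> **[K, Problem 6.2]** If $X$ is separable and reflexive, does its unit ball $B_X$ embed uniformly into a stable metric space?

He suspected that the first answer might be negative. Both problems are restated as open in [BSZ].

### Previous results

To my knowledge, positive answers were known only for special classes. For example, $L_p$ is itself stable for $1\le p<\infty$ [KM]. The ball of a space with an unconditional basis and finite cotype embeds uniformly into $\ell_2$ [OS].

For general reflexive spaces, only necessary conditions had been verified. Kalton [K] proved that they have his property $Q$. Baudier [B] introduced upper stability as a possible obstruction. Baudier, Schlumprecht and Zsák [BSZ] then showed that all reflexive spaces are upper stable.

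Two stronger forms of Problem 6.1 are known to fail.

- Raynaud [R, Théorème 4.1] proved that an infinite-dimensional Banach space with a uniformly equivalent *translation-invariant* stable metric contains some $\ell_p$. So Tsirelson's space has no such metric.
- Braga and Swift [BS] proved that some separable reflexive spaces embed coarsely into no *superstable* Banach space.

### New results

**Theorem A.** *On every reflexive Banach space $X$ there is a stable metric $\rho$ such that*
$$\tfrac13\|x-y\|\le\rho(x,y)\le\|x-y\|\qquad(x,y\in X).$$

This answers both problems positively, with a bi-Lipschitz embedding and without separability. By Raynaud's theorem, $\rho$ cannot in general be translation-invariant.

**Theorem B.** *There is a Banach space isomorphic to $\ell_2$ whose bi-Lipschitz embeddings into stable metric spaces all have distortion at least $3$.*

Theorem A and Kalton's theorem together give the following.

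**Corollary C.** *A metric space embeds coarsely (respectively, uniformly) into a reflexive Banach space if and only if it embeds coarsely (respectively, uniformly) into a stable metric space. In particular, it embeds uniformly into a reflexive space if and only if its metric is uniformly equivalent to a stable metric.*

Along the way we prove that every reflexive space embeds linearly into a reflexive space with a strong form of the approximation property (Theorem 5.2). For separable spaces, such an embedding is given by Zippin's theorem [Z].

### Method

Our argument has a parallel in the work of Ben Yaacov, Berenstein and Ferri [BBF]. They proved that a metrisable group is reflexively representable exactly when it has a compatible left-invariant stable metric. Their idea is to separate stability from the triangle inequality. One first uses weak compactness to build a stable *pre-metric*, that is, a symmetric nonnegative function vanishing exactly on the diagonal. One then corrects its triangle deficiency.

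Their pre-metric comes from weakly almost periodic functions on the group, so it is invariant and cannot serve here. Ours is
$$h(x,y)=\min_{A\in\mathcal S}\max\{\|x-Ay\|,\ \|Ay-Ax\|,\ \|Ax-y\|\},\tag{1}$$
where $\mathcal S$ is a suitable compact family of operators. The correction of [BBF], here simply a square root, already solves the separable problems (Sections 2 and 3). For the sharp result, we remove the triangle deficiency by making $\mathcal S$ a commutative semigroup on a larger space (Sections 4 and 5).

### Classical tools

Besides textbook facts, the proofs of Theorems A and B use four results.

**(F1)** (Kadec; see [DGZ, Chapter II].) Every separable Banach space has an equivalent locally uniformly rotund norm. Such a norm is strictly convex. For such a norm, $f_n\to f$ weakly and $\limsup\|f_n\|\le\|f\|$ imply $\|f_n-f\|\to0$.

**(F2)** (Feder and Saphar [FS].) Let $V$ be reflexive, let $\phi$ be a bounded linear functional on the space of compact operators on $V$, and let $c>\|\phi\|$. Then there are $v_n\in V$ and $f_n\in V^*$ with $\sum\|f_n\|\|v_n\|<c$ and $\phi(A)=\sum f_n(Av_n)$ for all compact $A$.

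**(F3)** (Davis, Figiel, Johnson and Pełczyński [DFJP].) Let $C$ be a weakly compact absolutely convex subset of a Banach space $E$. Let $\|\cdot\|_n$ be the gauge of $2^nC+2^{-n}B_E$. Then
$$V=\Big\{e\in E:\ \|e\|_V^2:=\sum_{n\ge1}\|e\|_n^2<\infty\Big\}$$
is a reflexive Banach space, the inclusion $V\to E$ is bounded, and $C\subset B_V$.

A *resolution* of a Banach space $E$ is a family $(P_\alpha)_{\alpha\le\mu}$ of contractive projections, indexed by ordinals, such that
$$P_0=0,\qquad P_\mu=I,\qquad P_\alpha P_\beta=P_{\min(\alpha,\beta)},$$
and $P_\lambda e=\lim_{\alpha\uparrow\lambda}P_\alpha e$ for every $e\in E$ and every limit ordinal $\lambda\le\mu$. Its *blocks* are the spaces $(P_{\alpha+1}-P_\alpha)E$, for $\alpha<\mu$.

**(F4)** (Lindenstrauss [L]; see [DGZ, Chapter VI].) Every nonseparable reflexive space has a resolution whose blocks all have strictly smaller density character.

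We also use that a bounded sequence in $C(K)$ converging pointwise to a continuous function converges weakly.

## 2. A stable pre-metric and two corrections

Let $X$ be a reflexive subspace of a Banach space $Z$. A net of operators $A_i:X\to Z$ converges *$*$-strongly* to $A$ if $A_ix\to Ax$ and $A_i^*z^*\to A^*z^*$ in norm, for all $x\in X$ and $z^*\in Z^*$.

An *approximating family* is a set $\mathcal S$ of linear contractions $X\to Z$ such that:

- $\mathcal S$ is $*$-strongly compact;
- $\mathcal S$ contains the inclusion map;
- the finite-rank members of $\mathcal S$ are $*$-strongly dense in $\mathcal S$.

Fix such a family and define $h$ on $X\times X$ by (1). All minima over $\mathcal S$ below are attained, by compactness and continuity.

**Lemma 2.1.** *Let $x\in X$, and let $(y_m)$ be a bounded sequence in $X$ with weak limit $y$ along an ultrafilter $\mathcal V$. Let $\psi,c_m,c:Z\to\mathbb R$ be $1$-Lipschitz. Assume that $\psi$ is convex and that $c_m\to c$ pointwise along $\mathcal V$. Then*
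$$\lim_{m,\mathcal V}\ \min_{A\in\mathcal S}\max\{\psi(Ay_m),\|Ay_m-Ax\|,c_m(Ax)\}
=\min_{A\in\mathcal S}\max\{\psi(Ay),\|Ay-Ax\|,c(Ax)\}.$$

*Proof.* Write $\Phi_m(A)$ and $\Phi(A)$ for the maxima on the left and on the right. All limits are along $\mathcal V$.

If $A\in\mathcal S$ has finite rank, then $Ay_m\to Ay$ in norm, so $\Phi_m(A)\to\Phi(A)$. Hence $\lim_m\min\Phi_m\le\Phi(A)$. Such $A$ are dense and $\Phi$ is continuous, so $\lim_m\min\Phi_m\le\min\Phi$.

Conversely, let $A_m$ minimise $\Phi_m$, and let $A\in\mathcal S$ be the $*$-strong limit of $(A_m)$. For $z^*\in Z^*$,
$$z^*(A_my_m)=(A_m^*z^*)(y_m)\longrightarrow(A^*z^*)(y).$$
So $A_my_m\to Ay$ weakly, while $A_mx\to Ax$ in norm. Continuous convex functions are weakly lower semicontinuous. Therefore
$$\lim_m\psi(A_my_m)\ge\psi(Ay),\qquad \lim_m\|A_my_m-A_mx\|\ge\|Ay-Ax\|.$$
Also $|c_m(A_mx)-c_m(Ax)|\le\|A_mx-Ax\|\to0$, so $c_m(A_mx)\to c(Ax)$. Thus $\lim_m\Phi_m(A_m)\ge\Phi(A)\ge\min\Phi$. ∎

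**Proposition 2.2.** *The function $h$ is symmetric and stable. For $x,y,z\in X$,*
$$\tfrac13\|x-y\|\le h(x,y)\le\|x-y\|,\qquad |h(x,z)-h(y,z)|\le\|x-y\|.\tag{2}$$

*Proof.* Symmetry is clear. Taking $A$ to be the inclusion gives the upper bound on $h$. The lower bound follows from
$$x-y=(x-Ay)+(Ay-Ax)+(Ax-y).$$
Each of the three terms in (1) is $1$-Lipschitz in $x$, which gives the last inequality in (2).

Let $(x_n)$ and $(y_m)$ be bounded. By reflexivity they have weak limits $x$ along $\mathcal U$ and $y$ along $\mathcal V$. Define convex $1$-Lipschitz functions on $Z$ by
$$\tau(z)=\lim_{n,\mathcal U}\|x_n-z\|,\qquad\sigma(z)=\lim_{m,\mathcal V}\|y_m-z\|.$$

Fix $n$. Apply Lemma 2.1 with the fixed vector $x_n$ and with $\psi=\|x_n-\cdot\|$, $c_m=\|y_m-\cdot\|$, $c=\sigma$. This gives
$$\lim_{m,\mathcal V}h(x_n,y_m)=\min_{A\in\mathcal S}\max\{\|x_n-Ay\|,\|Ay-Ax_n\|,\sigma(Ax_n)\}.$$

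Apply the lemma again, now to the sequence $(x_n)$ and the fixed vector $y$, with $\psi=\sigma$, $c_n=\|x_n-\cdot\|$, $c=\tau$. This gives
$$\lim_{n,\mathcal U}\lim_{m,\mathcal V}h(x_n,y_m)=\min_{A\in\mathcal S}\max\{\tau(Ay),\|Ay-Ax\|,\sigma(Ax)\}.$$

The right side is unchanged when $(x,\tau)$ and $(y,\sigma)$ are exchanged. Since $h$ is symmetric, the other iterated limit has the same value. ∎

**Proposition 2.3.**

1. *$\sqrt h$ is a stable metric on $X$.*
2. *If $Z=X$ and $\mathcal S$ is a commutative semigroup under composition, then $h$ itself is a stable metric.*

*Proof.* By (2), the bounded sets for $h$, for $\sqrt h$ and for the norm are the same. Stability is preserved by composition with a continuous function. So only the triangle inequalities need proof. Put $a=h(x,y)$ and $b=h(y,z)$.

For part 1, assume by symmetry that $a\le b$. By (2),
$$h(x,z)\le b+\|x-y\|\le b+3a\le(\sqrt a+\sqrt b)^2.$$
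In the language of [BBF], the square root is a correction function for $h$.

For part 2, let $A$ and $B$ attain the minima defining $h(x,y)$ and $h(y,z)$. Put $C=AB=BA\in\mathcal S$. Then
$$\begin{aligned}
\|x-Cz\|&\le\|x-Ay\|+\|A(y-Bz)\|\le a+b,\\
\|Cz-Cx\|&\le\|A(Bz-By)\|+\|B(Ay-Ax)\|\le a+b,\\
\|Cx-z\|&\le\|B(Ax-y)\|+\|By-z\|\le a+b.
\end{aligned}$$
Hence $h(x,z)\le a+b$. ∎

For example, suppose $X$ is reflexive and has a monotone basis, as Tsirelson's space does. The basis is shrinking, so the basis projections together with $I$ satisfy the hypothesis of part 2. This proves Theorem A for such spaces.

## 3. Approximating families for separable spaces

For a reflexive space $X$, let $K$ be $B_{X^*}$ with the weak topology. Let $H(X)$ be the space of functions $u:X^*\to\mathbb R$ that are continuous on $K$ and satisfy $u(tf)=tu(f)$ for all $t\ge0$. With the norm $\sup_K|u|$, it is a closed subspace of $C(K)$.

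The map
$$\iota_X:X\to H(X),\qquad(\iota_Xx)(f)=f(x),$$
is a linear isometry. Renorming $X$ changes $H(X)$ only by an equivalent norm.

**Lemma 3.1.** *Let $X$ be separable and reflexive, with $X^*$ locally uniformly rotund. Then there are finite-rank contractions $T_j:X\to H(X)$, $j\ge1$, converging $*$-strongly to $\iota_X$.*

*Proof.* Assume $X\ne0$. Choose nonzero finite-dimensional subspaces $Y_1\subset Y_2\subset\cdots$ with dense union. By strict convexity, each $g\in Y_j^*$ has a unique norm-preserving extension $e_j(g)\in X^*$. The map $e_j$ is positively homogeneous.

It is also norm continuous. Indeed, let $g_n\to g$. Every weak cluster point of $(e_j(g_n))_n$ extends $g$ and has norm at most $\|g\|$, so it equals $e_j(g)$. Thus $e_j(g_n)\to e_j(g)$ weakly, and in norm by (F1).

Similarly, for $f\in X^*$, the functionals $e_j(f|_{Y_j})$ have norm at most $\|f\|$ and converge weakly to $f$. So they converge to $f$ in norm.

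The unit sphere of $Y_j^*$ is compact. Using a finite partition of unity, approximate $e_j$ on this sphere within $1/j$ by a continuous map $e_j'$ with values in the convex hull of a finite subset of $B_{X^*}$. Extend $e_j'$ to $Y_j^*$ by positive homogeneity, and put $\varphi_j(f)=e_j'(f|_{Y_j})$.

The map $\varphi_j:X^*\to X^*$ is positively homogeneous and weak-to-norm continuous. Its range lies in a finite-dimensional subspace. Moreover, $\|\varphi_j(f)\|\le\|f\|$ and $\|\varphi_j(f)-f\|\to0$ for every $f$. Therefore
$$(T_jx)(f)=\varphi_j(f)(x)$$
defines a finite-rank contraction $T_j:X\to H(X)$.

For $x\in Y_j$ we have $\|T_jx-\iota_Xx\|\le\|x\|/j$. Hence $T_j\to\iota_X$ strongly.

Every functional on $H(X)$ is represented by a finite signed Radon measure $\nu$ on $K$, and
$$\|T_j^*\nu-\iota_X^*\nu\|\le\int_K\|\varphi_j(f)-f\|\,d|\nu|(f).$$
The integrands are lower semicontinuous, are bounded by $2$, and tend to $0$ pointwise. Dominated convergence finishes the proof. ∎

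This already settles Kalton's problems for separable spaces. By (F1) and reflexivity, we can renorm $X$ so that Lemma 3.1 applies. Then $\{T_j:j\ge1\}\cup\{\iota_X\}$ is an approximating family. The identity map from $X$ to the stable metric space $(X,\sqrt h)$ is a coarse and uniform equivalence.

## 4. Commutative approximating families

Say that a Banach space $V$ has the *diagonal approximation property* (DAP) if there is a family $(R_\gamma)$ of bounded finite-rank projections on $V$ such that:

- $R_\gamma R_\delta=0$ whenever $\gamma\ne\delta$;
- $I$ lies in the closure of $\operatorname{span}\{R_\gamma\}$ for the topology $\tau_c$ of uniform convergence on compact sets.

The DAP is invariant under isomorphisms, and finite-dimensional spaces have it.

**Proposition 4.1.** *If $V$ is reflexive and has the DAP, then there is an approximating family of operators $V\to V$ that is a commutative semigroup.*

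*Proof.* Discard any zero $R_\gamma$. Let $\mathcal D=\operatorname{span}\{R_\gamma\}$ and $\mathcal D_1=\{A\in\mathcal D:\|A\|\le1\}$. Let $\mathcal S$ be the closure of $\mathcal D_1$ in the strong operator topology.

The set $\mathcal D_1$ is a commutative semigroup of finite-rank contractions. Composition is jointly strongly continuous on contractions. So $\mathcal S$ is a commutative semigroup of contractions.

*The identity belongs to $\mathcal S$.* We adapt Grothendieck's argument that the approximation property of a reflexive space is metric. Suppose $I\notin\mathcal S$. By separation, there is a strongly continuous linear functional $\theta$ on the bounded operators with
$$\|\theta|_{\mathcal D}\|=\sup_{\mathcal D_1}|\theta|<\theta(I).$$
Extend $\theta|_{\mathcal D}$ to the compact operators with the same norm, and apply (F2). We obtain $f_n,v_n$ with $\sum\|f_n\|\|v_n\|<\theta(I)$ such that $\phi(A)=\sum f_n(Av_n)$ agrees with $\theta$ on $\mathcal D$.

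The series defines $\phi$ on all bounded operators. It is $\tau_c$-continuous, since we can rescale so that $v_n\to0$ and $\sum\|f_n\|<\infty$. The functional $\theta$ is also $\tau_c$-continuous. By the DAP,
$$\theta(I)=\phi(I)\le\sum\|f_n\|\|v_n\|<\theta(I),$$
a contradiction.

*The set $\mathcal S$ is $*$-strongly compact.* Every $A\in\mathcal D_1$, and hence every $A\in\mathcal S$, satisfies
$$AR_\gamma=R_\gamma A=a_\gamma(A)R_\gamma$$
for some scalars $a_\gamma(A)\in[-1,1]$. By the DAP, the ranges of the $R_\gamma$ span a dense subspace of $V$, and $\bigcap_\gamma\ker R_\gamma=0$. By reflexivity, the latter means that the ranges of the $R_\gamma^*$ span a dense subspace of $V^*$.

By Tychonoff's theorem, any net in $\mathcal S$ has a subnet $(A_i)$ along which every $a_\gamma$ converges. Then $(A_i)$ and $(A_i^*)$ converge pointwise in norm on dense subspaces. They are contractions, so they converge everywhere. The limit $A$ of $(A_i)$ lies in $\mathcal S$, and the limit of $(A_i^*)$ is $A^*$. This proves compactness.

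Finally, the strong topology is Hausdorff and coarser than the $*$-strong topology, so the two agree on $\mathcal S$. Hence $\mathcal D_1$ is $*$-strongly dense in $\mathcal S$. ∎

## 5. Embedding into a reflexive space with the DAP

Let $(P_\alpha)_{\alpha\le\mu}$ be a resolution of a Banach space $E$, and put $D_\alpha=P_{\alpha+1}-P_\alpha$. A bounded strongly convergent net converges in $\tau_c$. By transfinite induction, every $P_\beta$, and in particular $I$, lies in the $\tau_c$-closure of $\operatorname{span}\{D_\alpha\}$. This has two consequences.

**(R1)** The blocks span a dense subspace of $E$, and $\bigcap_\alpha\ker D_\alpha=0$.

**(R2)** If every block has the DAP, then so does $E$.

For (R2), let $(R_{\alpha,\gamma})_\gamma$ witness the DAP of $D_\alpha E$. The operators $R_{\alpha,\gamma}D_\alpha$ are finite-rank projections on $E$ with pairwise products zero. The $\tau_c$-closure of their span contains every $D_\alpha$, and hence contains $I$.

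**Lemma 5.1.** *Let $E$ have a resolution $(P_\alpha)$ whose blocks $E_\alpha$ have the DAP. Let $W\subset E$ be relatively weakly compact, invariant under every $P_\alpha$, and contain a neighbourhood of $0$ in each block. Then there is a reflexive space $V$ with the DAP, boundedly included in $E$, such that $W\subset B_V$.*

*Proof.* The closed absolutely convex hull $C$ of $W$ is weakly compact by Krein's theorem. Let $V$ be given by (F3). Each $P_\alpha$ maps $2^nC+2^{-n}B_E$ into itself, so it restricts to a contraction on $V$.

We check that these restrictions form a resolution of $V$. Let $v\in V$ and let $\lambda$ be a limit ordinal. The bounded net $(P_\alpha v)_{\alpha<\lambda}$ has a weak cluster point in $V$. The net converges to $P_\lambda v$ in $E$, so this cluster point is $P_\lambda v$. Thus $P_\lambda v$ lies in the weak closure, and so in the $V$-norm closure, of the subspace $\bigcup_{\beta<\lambda}P_\beta V$. For $w\in P_\beta V$ and $\beta\le\alpha<\lambda$,
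$$\|P_\alpha v-P_\lambda v\|_V=\|(P_\alpha-I)(P_\lambda v-w)\|_V\le2\|P_\lambda v-w\|_V.$$
Hence $P_\alpha v\to P_\lambda v$ in $V$.

Since $B_V$ contains a ball of $E_\alpha$, we have $E_\alpha\subset V$, and the norms of $E$ and $V$ are equivalent on $E_\alpha$. So the blocks of $V$ are the spaces $E_\alpha$ with equivalent norms. Now apply (R2). ∎

**Theorem 5.2.** *For every reflexive space $X$ there are a reflexive space $V$ with the DAP and bounded operators*
$$X\xrightarrow{\ i\ }V\xrightarrow{\ J\ }H(X)\qquad\text{with}\qquad Ji=\iota_X.$$
*In particular, $i$ is an isomorphic embedding.*

The operator $J$ is included in the statement to make the induction work.

*Proof.* The statement is unaffected by renorming $X$. It suffices to construct $E$, $(P_\alpha)$ and $W$ as in Lemma 5.1, together with bounded operators
$$U:X\to E,\qquad L:E\to H(X),\qquad LU=\iota_X,\qquad U(B_X)\subset W.\tag{3}$$
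Indeed, $U$ then maps $X$ boundedly into the space $V$ of that lemma, and we take $i=U$ and $J=L|_V$. We argue by induction on the density character of $X$.

**The separable case.** We use the sequence-space construction of Pełczyński [Pe]. Renorm $X$ and take $(T_j)$ from Lemma 3.1. Put $T_0=0$ and $T_\omega=\iota_X$. For $j<\omega$, let $F_j=(T_{j+1}-T_j)X$, a finite-dimensional space.

Let $E$ consist of the families $z=(z_j)_{j\le\omega}$ in $H(X)$ such that
$$z_0=0,\qquad z_{j+1}-z_j\in F_j\quad(j<\omega),\qquad \|z_j-z_\omega\|\to0.$$
With the supremum norm, $E$ is a closed subspace of $C([0,\omega]\times K)$. The maps
$$P_kz=(z_{\min(j,k)})_{j\le\omega},\qquad k\le\omega,$$
form a resolution. Its blocks $E_k$ are isometric to the $F_k$, so they have the DAP. Define
$$Ux=(T_jx)_{j\le\omega},\qquad Lz=z_\omega,\qquad W=\bigcup_{k\le\omega}P_kU(B_X)\ \cup\ \bigcup_{k<\omega}2^{-k}B_{E_k}.$$
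Then (3) holds, and $W$ is invariant and contains a ball of each block.

The second union in $W$ is norm compact. For the first, consider a sequence $P_{k_n}Ux_n$ with $x_n\in B_X$. Pass to a subsequence such that $k_n\to k$ in $[0,\omega]$ and $x_n\to x$ weakly. For each $j\le\omega$, the operators $T_{\min(j,k_n)}$ converge $*$-strongly to $T_{\min(j,k)}$. Therefore
$$(T_{\min(j,k_n)}x_n)(f)\longrightarrow(T_{\min(j,k)}x)(f)\qquad(f\in K).$$
Thus $P_{k_n}Ux_n\to P_kUx$ boundedly and pointwise on $[0,\omega]\times K$, and hence weakly. By the Eberlein–Šmulian theorem, $W$ is relatively weakly compact.

**The inductive step.** Let $X$ be nonseparable. By (F4), it has a resolution $(Q_\alpha)_{\alpha\le\mu}$ whose blocks $X_\alpha$ have smaller density character. The induction hypothesis gives $V_\alpha,i_\alpha,J_\alpha$ for each $X_\alpha$.

*The blocks.* Let $\pi_\alpha:V_\alpha\to G_\alpha=V_\alpha/i_\alpha X_\alpha$ be the quotient map. Put
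$$G=\Big(\bigoplus_{\alpha<\mu}G_\alpha\Big)_{c_0},\qquad F=H(X)\oplus_\infty G,\qquad Ux=(\iota_Xx,0).$$
Define $r_\alpha:H(X_\alpha)\to H(X)$ by $(r_\alpha u)(f)=u(f|_{X_\alpha})$. It is an isometry by the Hahn–Banach theorem. Define
$$U_\alpha:V_\alpha\to F,\qquad U_\alpha v=(r_\alpha J_\alpha v,\ \pi_\alpha v),$$
where $\pi_\alpha v$ is placed in coordinate $\alpha$ of $G$. Then
$$U_\alpha i_\alpha x=Ux\qquad(x\in X_\alpha).\tag{4}$$

The operator $U_\alpha$ is bounded below. Indeed, suppose $U_\alpha v_n\to0$. Then $\pi_\alpha v_n\to0$, so $v_n-i_\alpha x_n\to0$ for some $x_n\in X_\alpha$. By (4), $Ux_n\to0$. Hence $x_n\to0$ and $v_n\to0$.

It follows that $E_\alpha=U_\alpha V_\alpha$ is a closed reflexive subspace of $F$ with the DAP. Let $E$ be the closed span of the $E_\alpha$. By (4) and (R1), $UX\subset E$. Let $L:E\to H(X)$ be the first coordinate map, so that $LU=\iota_X$.

*The resolution.* For $\beta\le\mu$, define on $F$
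$$P_\beta(u,g)=(u\circ Q_\beta^*,\ g\,\mathbf 1_{[0,\beta)}).$$
These are linear contractions, with $P_\beta P_\gamma=P_{\min(\beta,\gamma)}$ and $P_\beta U=UQ_\beta$.

The restriction $(Q_\beta^*f)|_{X_\alpha}$ equals $f|_{X_\alpha}$ if $\alpha<\beta$, and equals $0$ otherwise. Functions in $H(X_\alpha)$ vanish at $0$. Hence $P_\beta$ is the identity on $E_\alpha$ for $\alpha<\beta$, and is zero on $E_\alpha$ for $\alpha\ge\beta$.

Consequently $E$ is invariant under each $P_\beta$. The identities $P_0=0$ and $P_\mu=I$, and continuity at limit ordinals, hold on each $E_\alpha$. By density and uniform boundedness they hold on $E$. So $(P_\beta)$ is a resolution of $E$ with blocks $E_\alpha$.

*The set $W$.* Put
$$W=U(B_X)\cup\bigcup_{\alpha<\mu}B_{E_\alpha}.$$
It is invariant under every $P_\beta$, and (3) holds. Each set in this union is weakly compact. By the Eberlein–Šmulian theorem, it remains to show that a sequence $(u_n,g_n)\in B_{E_{\alpha_n}}$ with pairwise distinct $\alpha_n$ is weakly null.

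The $g_n$ are bounded and disjointly supported in a $c_0$-sum, so they are weakly null.

Next, any bounded sequence $x_n\in X_{\alpha_n}$ is weakly null. Indeed, each $Q_{\alpha+1}-Q_\alpha$ kills all but at most one $x_n$. So by (R1) the only weak cluster point is $0$, and $X$ is reflexive. It follows that $\|f|_{X_{\alpha_n}}\|\to0$ for every $f\in X^*$.

Since $u_n$ is the image under the isometry $r_{\alpha_n}$ of a positively homogeneous function of norm at most $1$,
$$|u_n(f)|\le\|f|_{X_{\alpha_n}}\|\longrightarrow0.$$
Thus $(u_n)$ is bounded and pointwise null on $K$, so it is weakly null. This completes the induction. ∎

## 6. Proofs of the main theorems

**Proof of Theorem A.** By Theorem 5.2, we may regard $X$ isomorphically as a subspace of a reflexive space $V$ with the DAP. Scale the norm of $V$ so that $\|x\|_X\le\|x\|_V$ for $x\in X$. Then
$$\|v\|'=\inf_{x\in X}\big(\|x\|_X+\|v-x\|_V\big)$$
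is an equivalent norm on $V$ that agrees with $\|\cdot\|_X$ on $X$.

The space $(V,\|\cdot\|')$ is reflexive and has the DAP. By Proposition 4.1, it has an approximating family that is a commutative semigroup. By Propositions 2.2 and 2.3, the function $h$ in (1) is a stable metric on $V$ with
$$\tfrac13\|v-w\|'\le h(v,w)\le\|v-w\|'.$$
Let $\rho$ be its restriction to $X$. ∎

**Proof of Theorem B.** We use the ratio of the two iterated limits as a lower bound on distortion, as in Procházka [Pr, Section 3].

Label an orthonormal basis of $\ell_2$ as $z,u_1,u_2,\dots,v_1,v_2,\dots$, and put
$$\|w\|=\max\Big\{\frac{\|w\|_2}{\sqrt3},\ \sup_{p\ge q}\big|\langle w,\,-z+2u_p-2v_q\rangle\big|\Big\}.$$
This norm lies between $\|w\|_2/\sqrt3$ and $3\|w\|_2$.

Let $x_n=z+u_n$ and $y_m=v_m$. Then $\|x_n-y_m\|_2=\sqrt3$, and
$$\langle x_n-y_m,\,-z+2u_p-2v_q\rangle=-1+2\delta_{np}+2\delta_{mq}.$$
This equals $3$ if $(p,q)=(n,m)$, and equals $\pm1$ otherwise. Hence
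$$\|x_n-y_m\|=\begin{cases}1,&n<m,\\3,&n\ge m.\end{cases}$$

Suppose that $\Psi$ maps this space into a stable metric space $(M,d)$, and that
$$a\|w-w'\|\le d(\Psi w,\Psi w')\le b\|w-w'\|$$
for some $a,b>0$ and all $w,w'$. The sequences $(\Psi x_n)$ and $(\Psi y_m)$ are bounded. For a nonprincipal ultrafilter $\mathcal U$,
$$3a\le\lim_{m,\mathcal U}\lim_{n,\mathcal U}d(\Psi x_n,\Psi y_m)=\lim_{n,\mathcal U}\lim_{m,\mathcal U}d(\Psi x_n,\Psi y_m)\le b.$$
So $b/a\ge3$. ∎
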